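\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\sa}{\mathbf{sa}}
\newcommand{\opt}{\mathbf{opt}}
\newcommand{\val}{\mathbf{val}}
\newcommand{\SA}{\mathsf{SA}}
\newcommand{\lin}{\textsf{Max 2LIN}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
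\newcommand{\E}{\mathop{\mathrm{E}}}

\title{Local Algorithms for Every Level of the Sherali--Adams Hierarchy\\ and Nearly Matching Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The basic LP relaxation of a bounded-degree constraint satisfaction problem (CSP) can be approximated with a constant number of queries (Yoshida, STOC 2011). The $k$-th level of the Sherali--Adams hierarchy couples every $k$ variables, however distant, and so it appears to be a global relaxation. We prove that it is local on every instance, and we determine how far it sees.
(i) For every $k$ and every bounded-degree instance with $n$ variables, the value of the $k$-th level can be estimated within $\epsilon n$ using a number of queries independent of $n$. For fixed $\epsilon$, alphabet and degree, this number is $\exp(\exp(O(k\log k)))$.
(ii) On every instance, with no bound on the degree or the alphabet, discarding all sets of diameter greater than $(k/\epsilon)^{O(k)}$ changes the value of the $k$-th level by a factor of at most $1-\epsilon$.
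(iii) Both bounds are tight up to the factor $\log k$ in the top exponent: for \lin, diameter $\exp(\Omega(k))$ and $\exp(\exp(\Omega(k)))$ queries are necessary.

In particular, every level of the hierarchy is continuous under Benjamini--Schramm convergence. Our lower bound also gives bounded-degree instances that have no inconsistent cycle of length $o(\log n)$ and yet are certified to be far from satisfiable by $O(\log\log n)$ levels.
\end{abstract}

\section{Introduction}
An instance of a \textit{constraint satisfaction problem} (CSP) consists of $n$ variables over an alphabet of size $q$ and $m$ constraints, each involving a few variables. The goal is to satisfy as many constraints as possible. A basic example is \lin, where the variables take values in $\{\pm1\}$ and each constraint reads $x_ux_v=1$ or $x_ux_v=-1$.

The canonical linear programming (LP) relaxations of a CSP form the \textit{Sherali--Adams hierarchy}~\cite{SA90}. Its $k$-th level, $\SA_k$, asks for a distribution over assignments to every set of at most $k$ variables, with consistent marginals. In terms of worst-case ratios, the constant levels are as strong as all LP relaxations of polynomial size~\cite{CLRS16,KMR17}, and these ratios are well understood. Fernandez de la Vega and Kenyon-Mathieu~\cite{FK07} and Charikar, Makarychev and Makarychev~\cite{CMM09} showed that the hierarchy does not improve on the trivial bound for \textsf{Max Cut} until very high levels. Ghosh and Tulsiani~\cite{GT18} showed, for every CSP, that an integrality gap of the basic LP yields another instance with nearly the same gap at every constant level.

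Much less is known about the value of $\SA_k$ on a \textit{given} instance. The results above use sparse random instances, and their proofs depend on these being locally trees. In this paper we consider arbitrary instances and ask the following.
\begin{quote}
Can a constant level of the Sherali--Adams hierarchy detect any global feature of a bounded-degree instance? Or can its value always be estimated with constantly many queries?
\end{quote}
Here we work in the \textit{bounded-degree model}~\cite{GR02}: each variable occurs in at most $t$ constraints, and a query returns one constraint containing a specified variable. Constantly many queries are known to suffice for sparse packing and covering LPs~\cite{KMW06} and for the basic LP of every CSP~\cite{Yos11}. In these LPs each variable occurs in boundedly many inequalities. In $\SA_k$, a single marginal is tied to $\Theta(n^{k-1})$ sets spread over the whole instance. Such long-range conditions can matter. For example, the basic semidefinite relaxation of \textsf{Max Cut} separates random regular graphs from random regular bipartite graphs, although the two look the same locally.

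Our first result answers the question for every level and every CSP. Let $\sa_k(\calI)$ be the optimal value of $\SA_k$ on an instance $\calI$. We always assume that $k\ge2$ and that $k$ is at least the arity of the constraints.

\begin{theorem}\label{thr:upper}
For all $q,t,k$ and $\epsilon\in(0,1)$, there are a radius $R=(qtk/\epsilon)^{O(k)}$ and a deterministic rule with the following property. On every instance $\calI$ of degree at most $t$, the rule defines a feasible solution $\{\mu_S\}$ of $\SA_k$ with value at least $\sa_k(\calI)-\epsilon n$, and $\mu_S$ depends only on the $R$-neighborhood of $S$. Consequently, $\sa_k(\calI)$ can be estimated within $\pm\epsilon n$, with probability at least $2/3$, using $\exp((qtk/\epsilon)^{O(k)})$ queries.
\end{theorem}

The reason is a structural fact that needs no bound on the degree. Let $\SA_{k,r}$ be the weaker LP that has distributions only for the sets of at most $k$ variables whose pairwise distances are at most $r$. Let $\sa_{k,r}(\calI)$ be its optimal value.

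\begin{theorem}\label{thr:local}
For every $k$ and $\epsilon\in(0,1)$ there is $r=(k/\epsilon)^{O(k)}$ such that every instance $\calI$, of any degree and over any finite alphabet, satisfies
\[ (1-\epsilon)\,\sa_{k,r}(\calI)\le \sa_k(\calI)\le \sa_{k,r}(\calI). \]
\end{theorem}

An exponential radius may look wasteful, since a set of $k$ variables can hold a path of length only $k$. It turns out to be necessary, and so is the doubly exponential number of queries.

\begin{theorem}\label{thr:lower}
There are absolute constants $t_0,\epsilon_0,c>0$ such that the following hold for all sufficiently large $k$ and for \lin{} instances of degree at most $t_0$.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(i)] Some instance $\calI$ has $\sa_k(\calI)\le(1-\epsilon_0)m$, while $\sa_{k,r}(\calI)=m$ for every $r\le 2^{ck}$.
\item[(ii)] For infinitely many $n$, estimating $\sa_k(\calI)$ within $\pm\epsilon_0n/3$ with probability at least $2/3$ requires $2^{2^{ck}}$ queries.
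\end{itemize}
\end{theorem}

Thus, for small constant $\epsilon$, both the logarithm of the radius and the double logarithm of the query complexity lie between $\Omega(k)$ and $O(k\log k)$. We do not close this remaining factor of $\log k$.

A sequence of bounded-degree instances over a fixed finite set of predicates is said to \textit{converge locally}~\cite{BS01} if, for every $R$, the isomorphism type of the $R$-neighborhood of a uniformly random variable converges in distribution. Let $\opt(\calI)$ denote the integral optimum and $n(\calI)$ the number of variables. Theorem~\ref{thr:upper} has the following consequences.

\begin{corollary}\label{cor:limit}
Fix $q$, $t$ and $k$.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(i)] If $\calI_1,\calI_2,\ldots$ converges locally, then $\sa_k(\calI_i)/n(\calI_i)$ converges. Its limit is at least $\limsup_i\opt(\calJ_i)/n(\calJ_i)$ for every sequence $\calJ_1,\calJ_2,\ldots$ with the same local limit.
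\item[(ii)] Suppose that $\opt(\calI)\ge\alpha\,\sa_k(\calI)$ on some class of instances, where $0<\alpha\le1$. Then, for every $\epsilon>0$, a constant-query algorithm outputs on this class a value in $[\alpha\,\opt(\calI)-\epsilon n,\ \opt(\calI)]$ with probability at least $2/3$.
\end{itemize}
\end{corollary}

Part (i) turns any two locally indistinguishable families with different optima into an integrality gap for all constant levels. No assumption on girth or randomness is needed.

We give one more application. Call a \lin{} instance \textit{$g$-consistent} if the right-hand sides multiply to $1$ along every closed walk of length at most $g$. The random instances of~\cite{CMM09} require $n^{\Omega(1)}$ levels. The next theorem shows how little of this follows from the absence of short inconsistent cycles alone.

\begin{theorem}\label{thr:loglog}
There is an infinite family of bounded-degree $\Omega(\log n)$-consistent instances with $\sa_k(\calI)\le(1-\epsilon_0)m$ for some $k=O(\log\log n)$. Conversely, for every fixed $\epsilon>0$, all sufficiently large $\Omega(\log n)$-consistent instances have $\sa_k(\calI)\ge(1-\epsilon)m$ for some $k=\Omega(\log\log n/\log\log\log n)$.
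\end{theorem}

\paragraph{Related Work:}
The closest algorithmic result is Yoshida's constant-query oracle for the basic LP~\cite{Yos11}, which builds on the distributed algorithm of Kuhn, Moscibroda and Wattenhofer~\cite{KMW06}. Theorem~\ref{thr:upper} extends it to the entire hierarchy. We know of no earlier bound independent of $n$ for general $k$.

The closest structural results are~\cite{CMM09,GT18}. Charikar et al.\ obtain consistent local distributions by rounding local Euclidean embeddings. Ghosh and Tulsiani introduce \textit{consistent partitioning schemes} and use them to glue distributions defined on small clusters. We use both ideas. Their embeddings are built for sparse random graphs and hypergraphs, where they reach far more levels than ours. Our contribution is a scheme for every graph. It rests on a theorem of Deza and Maehara~\cite{DM90} about small powers of metrics. See Arora et al.~\cite{ALN12} for the study of locally embeddable metrics.

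On the side of refutation, O'Donnell and Schramm~\cite{OS21} showed that the hierarchy can imitate spectral arguments by averaging small positive semidefinite matrices. This was developed further by Hopkins, Schramm and Trevisan~\cite{HST20}, and by Kothari and Lin~\cite{KL26}, who formulate an approximate Cauchy--Schwarz inequality. Lemma~\ref{lmm:cs} below is a simple inequality of this kind. On bounded-degree graphs, the bounds of~\cite{OS21,HST20} use $n^{\Omega(1)}$ levels. Dinur, Filmus, Harsha and Tulsiani~\cite{DFHT21} used cocycles on the complexes of Lubotzky, Samuels and Vishne~\cite{LSV05} as hard instances of \textsf{3XOR}. We use cocycles of one lower dimension on such quotients, and prove that they are easy. The matrices and the zigzag argument in that proof come from Lafforgue's proof of strong property (T)~\cite{Laf08}.

\paragraph{Proof Overview:}
For Theorem~\ref{thr:local}, we would like to cut the instance into random pieces of bounded diameter while cutting few edges. This is impossible on an expander. However, $\SA_k$ only needs a consistent random partition of each set of $k$ variables. On $k$ points, the $1/(2k)$-th power of any metric is Euclidean. Gaussian rounding therefore gives consistent partitions that rarely separate neighbors and very rarely join distant points. We then make the latter probability exactly zero. To do so we truncate in M\"obius coordinates on the partition lattice, where consistency is automatic, and restore nonnegativity by mixing.

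For Theorem~\ref{thr:upper}, it remains to solve $\SA_{k,r}$, in which each variable meets boundedly many sets. We replace its inequalities by one smooth penalty per variable and run the Frank--Wolfe method~\cite{FW56} on a cube. Each iteration is local. The resulting solution is nearly feasible, and we repair it locally.

For Theorem~\ref{thr:lower}, we take a finite quotient of a lattice in $\SL_3(\bbF_2((\varpi)))$, and we let the equations describe a connected double cover of it. A solution of $\SA_k$ gives a correlation function on $\SL_3$ whose $k\times k$ Gram matrices are positive semidefinite. We show that such a function changes little as the distance is doubled $\Omega(k)$ times. If most equations are satisfied, the correlation is close to $1$ at bounded distance. By mixing, it is close to $0$ at distance $O(\log n)$. These facts are incompatible once $k$ is a large multiple of $\log\log n$. Choosing the quotient at random hides the inconsistent cycles from query algorithms.

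\paragraph{Organization:}
Section~\ref{sec:pre} contains definitions and the three published results that we use. Theorem~\ref{thr:local} is proved in Section~\ref{sec:local}, and Theorem~\ref{thr:upper} and Corollary~\ref{cor:limit} in Section~\ref{sec:alg}. Section~\ref{sec:lower} proves Theorems~\ref{thr:lower} and~\ref{thr:loglog}. The appendices contain the proofs of the lemmas deferred from Sections~\ref{sec:alg} and~\ref{sec:lower}.

\section{Preliminaries}\label{sec:pre}
\subsection{Definitions}
We write $[q]=\{0,\ldots,q-1\}$ with $q\ge2$, and $\log$ is the logarithm to base $2$.

\begin{definition}
An instance $\calI=(V,\calP)$ has a set $V$ of $n$ variables and a multiset $\calP$ of $m$ constraints. A constraint $P$ has a nonempty scope $V(P)\subseteq V$ and a payoff function $P:[q]^{V(P)}\to[0,1]$. The degree of $\calI$ is the largest number of constraints containing one variable. In the bounded-degree model, a query $(v,i)$ returns the $i$-th constraint containing $v$, if there is one.
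\end{definition}

Two variables are \textit{adjacent} if they share a scope, and $\dist$ is the resulting graph distance. A set of variables is \textit{$r$-short}, for an integer $r\ge1$, if its pairwise distances are at most $r$. Every scope is $r$-short. The \textit{$R$-neighborhood} of a set $S$ consists of $S$ and the constraints that contain a variable within distance $R$ of $S$. If the degree is at most $t$ and scopes have size at most $k$, then $m\le tn$, and at most $(tk)^R$ variables lie within distance $R$ of a given one.

\begin{definition}
Let $\calS$ be a family of subsets of $V$ that is closed under taking subsets and contains all scopes. For $S\in\calS$, let $\mu_S$ be a signed measure on $[q]^S$ of total mass $1$. The family $\mu$ is \textit{consistent} if the marginal of $\mu_S$ on $U$ is $\mu_U$ whenever $U\subseteq S$. Its value is
\[ \val(\mu)=\sum_{P\in\calP}\ \sum_{a\in[q]^{V(P)}}P(a)\,\mu_{V(P)}(a). \]
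The LP $\SA_k$ maximizes $\val(\mu)$ over nonnegative consistent families on all sets of size at most $k$. The LP $\SA_{k,r}$ does the same on the $r$-short sets of size at most $k$.
\end{definition}

\subsection{Basic Tools}
The upper bounds use one external fact.

\begin{lemma}[Deza and Maehara~\cite{DM90}]\label{lmm:dm}
If $\rho$ is a metric on at most $k$ points and $0<a\le0.72/k$, then $\rho^a$ embeds isometrically in a Euclidean space.
\end{lemma}

The lower bounds use two more. Let $F=\bbF_2((\varpi))$ be the field of Laurent series and $\calO=\bbF_2[[\varpi]]$. Let $\ord$ be the $\varpi$-adic valuation and $|a|=2^{-\ord(a)}$. We put $G=\SL_3(F)$ and $K=\SL_3(\calO)$. The group $G$ is unimodular, and $K$ is a compact open subgroup.

\begin{lemma}[Cartwright and Steger~\cite{CS98}; see Section~4 of~\cite{LSV05}]\label{lmm:lattice}
There is a finitely generated discrete subgroup $\Gamma$ of $G$ with $G=\Gamma K$ and $\Gamma\cap K=\{1\}$ that is isomorphic to a subgroup of $\GL_9(\bbF_2(\varpi))$.
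\end{lemma}

The cited statement concerns $\PGL_3(F)$ and $\PGL_3(\calO)$. Every unit of $\calO$ has a unique cube root. Hence $G$ embeds in $\PGL_3(F)$ with index $3$, and $K$ maps onto $\PGL_3(\calO)$. Intersecting the cited group with $G$ gives the form above.

\begin{lemma}[Howe and Moore~\cite{HM79}]\label{lmm:hm}
In a continuous unitary representation of $G$ without nonzero invariant vectors, every matrix coefficient tends to $0$ at infinity.
\end{lemma}

\section{Locality of $\SA_k$}\label{sec:local}
In this section we prove Theorem~\ref{thr:local}. Following~\cite{GT18}, a \textit{partitioning scheme of order $k$} gives each $S\subseteq V$ with $|S|\le k$ a distribution $\Pi_S$ over partitions of $S$, such that restricting a sample of $\Pi_S$ to $U\subseteq S$ yields a sample of $\Pi_U$. A \textit{signed scheme} is defined in the same way, with signed measures of total mass $1$. A partition is \textit{$r$-short} if all its blocks are.

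\begin{lemma}\label{lmm:scheme}
For every $k\ge2$ and $\epsilon\in(0,1)$ there is $r=(k/\epsilon)^{O(k)}$ such that every graph has a partitioning scheme of order $k$ with the following properties. It is supported on $r$-short partitions. It separates any two adjacent vertices with probability at most $\epsilon$. The distribution $\Pi_S$ depends only on the restriction of $\min(\dist,r)$ to $S$.
\end{lemma}

We first construct a scheme in which long blocks are merely unlikely.

\begin{lemma}\label{lmm:gauss}
For all integers $d,r\ge1$, every graph has a partitioning scheme $\Pi^0$ of order $k$ that separates adjacent vertices with probability at most $d\,r^{-1/(2k)}$ and joins vertices at distance greater than $r$ with probability at most $(2/3)^d$. The distribution $\Pi^0_S$ depends only on the restriction of $\min(\dist,r)$ to $S$.
\end{lemma}
\begin{proof}
The function $\rho=\min(\dist,r)$ is a metric. Define
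\[ c(u,v)=\exp\bigl(-(\rho(u,v)/r)^{1/k}\bigr). \]
Let $|S|\le k$. By Lemma~\ref{lmm:dm} there are Euclidean points $p_u$, $u\in S$, with $\|p_u-p_v\|^2=(\rho(u,v)/r)^{1/k}$. The Gaussian kernel $\exp(-\|p-p'\|^2)$ is positive semidefinite, so $c$ restricted to $S$ is a covariance matrix with unit diagonal. Draw $d$ independent centered Gaussian vectors with this covariance. Put $u$ and $v$ in the same block if their coordinates have the same sign in all $d$ vectors. Since $c(u,v)$ does not depend on $S$, this defines a scheme.

In one vector, the signs at $u$ and $v$ differ with probability $\arccos(c(u,v))/\pi$. This is at most $\sqrt{1-c(u,v)}$, because $1-\cos\theta\ge2\theta^2/\pi^2$ on $[0,\pi]$. For adjacent vertices $1-c(u,v)\le r^{-1/k}$, and the union bound gives the first claim. At distance greater than $r$ we have $c(u,v)=\exp(-1)<1/2$. The signs then differ with probability at least $1/3$, which gives the second claim.
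\end{proof}

To remove long blocks entirely, we change coordinates. For partitions $\sigma,\tau$ of $S$, write $\tau\ge\sigma$ if $\tau$ is equal to or coarser than $\sigma$, and let $|\sigma|$ be the number of blocks. For a signed measure $\Pi_S$, put $\widehat\Pi_S(\sigma)=\sum_{\tau\ge\sigma}\Pi_S(\tau)$. This is the mass of the event that no block of $\sigma$ is split.

If $\sigma$ is a partition of $U\subseteq S$, then the transform of the restriction of $\Pi_S$ to $U$, evaluated at $\sigma$, equals $\widehat\Pi_S$ at $\sigma$ extended by singletons. The transform is invertible. Therefore:
\begin{quote}
($*$) A family $\{\Pi_S\}$ is a signed scheme if and only if $\widehat\Pi_S(\sigma)$ depends only on the non-singleton blocks of $\sigma$, and equals $1$ when there are none.
\end{quote}
The inverse is $\Pi_S(\sigma)=\sum_{\tau\ge\sigma}\mathrm{M}(\sigma,\tau)\widehat\Pi_S(\tau)$, where $\mathrm{M}$ is the M\"obius function of the partition lattice. We have $\mathrm M(\sigma,\sigma)=1$. If the blocks of $\tau$ contain $b_1,b_2,\ldots$ blocks of $\sigma$, then $|\mathrm{M}(\sigma,\tau)|=\prod_i(b_i-1)!$. This counts the permutations of the blocks of $\sigma$ whose cycles form $\tau$. Counting permutations by their number of cycles gives
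\begin{equation}\label{eq:mobius}
\sum_{\tau\ge\sigma}|\mathrm{M}(\sigma,\tau)|\,z^{|\sigma|-|\tau|}=\prod_{i=1}^{|\sigma|-1}(1+iz).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lmm:scheme}]
Let $z=1/(2k^2)$. Choose $d=O(k\log k+\log(1/\epsilon))$ with $k!\,(2/3)^d\le\epsilon z^k/4$, and put $r=\lceil(2d/\epsilon)^{2k}\rceil=(k/\epsilon)^{O(k)}$. Let $\Pi^0$ be given by Lemma~\ref{lmm:gauss}. Define $\Pi^1$ and $\Pi^2$ by
\[ \widehat\Pi^1_S(\sigma)=\widehat\Pi^0_S(\sigma)\cdot\mathbf 1[\sigma\text{ is $r$-short}],\qquad
\widehat\Pi^2_S(\sigma)=z^{|S|-|\sigma|}\cdot\mathbf 1[\sigma\text{ is $r$-short}]. \]
Both are signed schemes by ($*$), as $|S|-|\sigma|=\sum_{B\in\sigma}(|B|-1)$. If $\sigma$ is not $r$-short, then neither is any $\tau\ge\sigma$, and so $\Pi^1_S(\sigma)=\Pi^2_S(\sigma)=0$.

Now let $\sigma$ be $r$-short. Every $\tau$ that is not $r$-short has $0\le\widehat\Pi^0_S(\tau)\le(2/3)^d$. Applying~\eqref{eq:mobius} with $1$ in place of $z$, we get
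\[ \Pi^1_S(\sigma)\ge\Pi^0_S(\sigma)-k!\,(2/3)^d\ge-\epsilon z^k/4. \]
For $\Pi^2$ we separate the term $\tau=\sigma$ and bound the others by~\eqref{eq:mobius}:
\[ \Pi^2_S(\sigma)\ge z^{|S|-|\sigma|}\Bigl(2-\prod_{i<k}(1+iz)\Bigr)\ge z^k\bigl(2-\exp(1/4)\bigr)\ge z^k/2. \]
Thus $\Pi=(1-\epsilon/2)\Pi^1+(\epsilon/2)\Pi^2$ is nonnegative, and it is a scheme supported on $r$-short partitions. On an adjacent pair, $\Pi^1$ agrees with $\Pi^0$. So the pair stays together with probability at least $(1-\epsilon/2)(1-d\,r^{-1/(2k)})\ge1-\epsilon$.

It remains to check the dependence on distances. Deciding whether a block is $r$-short uses $\min(\dist,r+1)$. Hence all three assertions hold with $r+1$ in place of $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:local}]
A solution of $\SA_k$ restricts to a solution of $\SA_{k,r}$, which gives the second inequality. For the first, take $r$ and $\Pi$ from Lemma~\ref{lmm:scheme} with error $\epsilon/k$. Let $\nu$ be a feasible solution of $\SA_{k,r}$. For $|S|\le k$, define
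\begin{equation}\label{eq:glue}
\mu_S=\E_{\sigma\sim\Pi_S}\ \bigotimes_{B\in\sigma}\nu_B .
\end{equation}
This makes sense because every block is $r$-short. For $U\subseteq S$, the marginal of the product on $U$ is $\bigotimes_B\nu_{B\cap U}$, and the restriction of $\sigma$ to $U$ has law $\Pi_U$. Hence $\mu$ is feasible for $\SA_k$.

A scope consists of at most $k$ pairwise adjacent variables, so it forms a single block with probability at least $1-\epsilon$. Payoffs are nonnegative, and therefore $\val(\mu)\ge(1-\epsilon)\val(\nu)$.
\end{proof}

\section{A Local Algorithm for $\SA_k$}\label{sec:alg}
In this section we prove Theorem~\ref{thr:upper}. Fix an instance of degree at most $t$. Put $\eta=\epsilon/10$ and $Q=q^k$, and let $r$ be given by Theorem~\ref{thr:local} with error $\eta/t$. Let $\calS$ be the family of $r$-short sets of size at most $k$. A variable lies in at most $D=(tk)^{rk}$ of them.

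We first eliminate the consistency equations. Introduce a coordinate $y_{U,b}\in[0,1]$ for each nonempty $U\in\calS$ and each $b\in([q]\setminus\{0\})^U$. For $S\in\calS$ and $a\in[q]^S$, expand the polynomial
\[ \prod_{v\in S:\,a_v\ne0}X_{v,a_v}\ \prod_{v\in S:\,a_v=0}\Bigl(1-\sum_{j\ne0}X_{v,j}\Bigr) \]
and replace each nonconstant monomial $\prod_{v\in U}X_{v,b_v}$ by $y_{U,b}$. Call the result $\mu^y_S(a)$. It is an affine function of $y$ with at most $Q$ terms, each with coefficient $\pm1$.

Summing over $a_v$ turns the factor of $v$ into $1$, so $\mu^y$ is consistent for every $y$. Conversely, every feasible solution $\nu$ of $\SA_{k,r}$ equals $\mu^y$ for $y_{U,b}=\nu_U(b)$. Only nonnegativity remains to be enforced. We measure its failure near a variable $v$ by
\[ \viol_v(y)=\max\Bigl(0,\ \max_{S\in\calS,\,S\ni v}\ \max_{a\in[q]^S}\bigl(-\mu^y_S(a)\bigr)\Bigr). \]

The next lemma says that violations can be repaired locally. It is a robustness statement of the kind used in~\cite{RS09,Yos11}, and it is proved in Appendix~\ref{apx:robust}.

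\begin{lemma}\label{lmm:robust}
Let $\Lambda=2t^2Q^5/\eta$. For every $y$ in the unit cube there is a feasible solution $\nu$ of $\SA_{k,r}$ with
\[ \val(\nu)\ge\val(\mu^y)-\Lambda\sum_{v}\viol_v(y)-\eta n. \]
The distribution $\nu_S$ depends only on $\mu^y_S$ and on the numbers $\viol_v(y)$ for $v\in S$.
\end{lemma}

\begin{lemma}\label{lmm:fw}
There are $T=(qtk/\epsilon)^{O(k)}$ and a point $y$ of the unit cube such that
\[ \val(\mu^y)-\Lambda\sum_v\viol_v(y)\ge\sa_{k,r}(\calI)-3\eta n, \]
and each $y_{U,b}$ is determined by the $3rT$-neighborhood of $U$.
\end{lemma}
\begin{proof}
Put $\lambda=\Lambda\ln(1+DQ)/\eta$, and define
\[ h_v(y)=\frac1\lambda\ln\Bigl(1+\sum_{S\in\calS,\,S\ni v}\ \sum_{a}\exp\bigl(-\lambda\mu^y_S(a)\bigr)\Bigr),\qquad
f(y)=\val(\mu^y)-\Lambda\sum_vh_v(y). \]
Then $\viol_v\le h_v\le\viol_v+\eta/\Lambda$, and $f$ is concave. Consider a direction of $\ell_\infty$-norm at most $1$. The second derivative of $h_v$ in this direction is $\lambda$ times the variance of a random variable bounded by $Q$ in absolute value. So the second derivative of $f$ is at least $-Hn$, where $H=\Lambda\lambda Q^2$.

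Let $\omega=\eta/H$ and $y^{0}=0$. Given $y^i$, let $s^i$ be the $0$--$1$ vector that marks the positive coordinates of $\nabla f(y^i)$, and set
\[ y^{i+1}=(1-\omega)y^i+\omega s^i. \]
Let $y^*$ represent an optimal solution of $\SA_{k,r}$, so that $f(y^*)\ge\sa_{k,r}(\calI)-\eta n$. Put $\Delta_i=f(y^*)-f(y^i)$. The choice of $s^i$ and concavity give
\[ \langle\nabla f(y^i),s^i-y^i\rangle\ge\langle\nabla f(y^i),y^*-y^i\rangle\ge\Delta_i. \]
By Taylor's theorem, $\Delta_{i+1}\le(1-\omega)\Delta_i+\omega^2Hn/2$. The point $y^0$ represents the all-zero assignment, so $f(y^0)\ge-\eta n$ and $\Delta_0\le2tn$. For $T=\lceil\ln(2t/\eta)/\omega\rceil$ we obtain
\[ \Delta_T\le(1-\omega)^T\,2tn+\omega Hn/2\le2\eta n. \]
Since $\viol_v\le h_v$, the point $y=y^T$ satisfies the claimed inequality. The number $T$ is polynomial in $Q,t,k,r$ and $1/\eta$, and hence it is $(qtk/\epsilon)^{O(k)}$.

Finally, the coordinate $y_{U,b}$ occurs in $\val(\mu^y)$ only through scopes containing $U$, and it occurs in $h_v$ only if $v$ is within distance $r$ of $U$. The sets occurring in $h_v$ lie within distance $r$ of $v$, and they can be listed from the $2r$-neighborhood of $v$. Thus $y^{i+1}_{U,b}$ is determined by the $3r$-neighborhood of $U$ and by the coordinates of $y^i$ on sets within distance $2r$ of $U$. The locality claim follows by induction.
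\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:upper}]
Take $y$ from Lemma~\ref{lmm:fw}, repair it to $\nu$ by Lemma~\ref{lmm:robust}, and extend $\nu$ to $\mu$ by~\eqref{eq:glue}. The last step loses at most $(\eta/t)m\le\eta n$. So $\mu$ is feasible for $\SA_k$, and
\[ \sa_k(\calI)\ge\val(\mu)\ge\sa_{k,r}(\calI)-5\eta n\ge\sa_k(\calI)-\epsilon n/2. \]
Each $\mu_S$ is determined by the $R$-neighborhood of $S$ for $R=3r(T+1)$. No step uses the names of the variables.

For the estimate, write $\val(\mu)=\sum_vw_v$, where
\[ w_v=\sum_{P:\,v\in V(P)}\frac{1}{|V(P)|}\ \E_{a\sim\mu_{V(P)}}[P(a)]\in[0,t]. \]
The number $w_v$ depends only on the isomorphism type of the $(R+1)$-neighborhood of $v$, which can be read with $t(tk)^{R+1}$ queries. By Hoeffding's inequality, $O(t^2/\epsilon^2)$ random variables $v$ suffice to estimate $\sum_vw_v$ within $\epsilon n/2$ with probability at least $2/3$.
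\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
For every $\epsilon$, the number $\sa_k(\calI)/n$ is within $\epsilon$ of the average of $w_v$, which is a bounded function of a neighborhood of fixed radius. So it converges along a locally convergent sequence, to a limit determined by the local limit. Together with $\sa_k(\calJ_i)\ge\opt(\calJ_i)$, this proves (i). For (ii), obtain an estimate $x$ of $\sa_k(\calI)$ within $\epsilon n/2$ and output $\alpha(x-\epsilon n/2)$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}
In this section we prove Theorems~\ref{thr:lower} and~\ref{thr:loglog}. Fix the group $\Gamma$ of Lemma~\ref{lmm:lattice}, which is infinite, and a finite symmetric generating set $\Sigma$ with $1\notin\Sigma$. The \textit{length} of an element is its word length in $\Sigma$.

\paragraph{Construction of the quotients:}
View $\Gamma$ as a subgroup of $\GL_9(\bbF_2(\varpi))$, and let $f\in\bbF_2[\varpi]$ be a common denominator of the entries of the generators. Let $c_1\ge1$ bound the degrees of $f$ and of the entries of $f\sigma$ for all $\sigma\in\Sigma$. For an irreducible polynomial $\pp$ of degree $e>c_1$, let $N_\pp$ be the kernel of reduction modulo $\pp$. It is a normal subgroup of $\Gamma$ of index at most $2^{81e}$.

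If $\gamma\ne1$ has length $\ell$, then $f^\ell(\gamma-I)$ has a nonzero entry, which is a polynomial of degree at most $c_1\ell$. Every $\pp$ with $\gamma\in N_\pp$ divides this entry. This proves the first two of the following properties.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(Q1)] Every nontrivial element of $N_\pp$ has length at least $e/c_1$.
\item[(Q2)] A nontrivial element of length $\ell$ lies in $N_\pp$ for at most $c_1\ell$ choices of $\pp$.
\item[(Q3)] There is a surjective homomorphism $\chi_\pp:N_\pp\to\{\pm1\}$.
\end{itemize}
For (Q3), the image of $N_\pp$ modulo $\pp^i$ is a finite $2$-group. It is nontrivial for large $i$, since $N_\pp$ is infinite. A nontrivial finite $2$-group has a quotient of order $2$.

\paragraph{Construction of the instances:}
Let $N=N_\pp$, and let $\chi:N\to\{\pm1\}$ be a homomorphism. Choose $\theta:\Gamma\to\{\pm1\}$ with $\theta(\delta\gamma)=\chi(\delta)\theta(\gamma)$ for all $\delta\in N$ and $\gamma\in\Gamma$. This amounts to one free sign for each coset. The instance $\calI(\pp,\chi,\theta)$ has the cosets $N\gamma$ as its variables. For each coset $N\gamma$ and each $\sigma\in\Sigma$, it has the constraint
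\[ x_{N\gamma}\,x_{N\gamma\sigma}=\theta(\gamma)\,\theta(\gamma\sigma). \]
The right-hand side does not depend on the representative $\gamma$, and the two variables are distinct by (Q1). We have $m=|\Sigma|n$, and the degree is $t_0=2|\Sigma|$. The constraints at a variable are indexed by $\sigma$ and by whether the variable comes first or second.

If $\chi$ is trivial, then $\theta$ is a satisfying assignment. For any $\chi$, a closed walk from $N\gamma$ spells an element $\delta\in N$, and its right-hand sides multiply to $\theta(\gamma)\theta(\gamma\delta)$. By (Q1), the instance is therefore $g$-consistent for every $g<e/c_1$.

\paragraph{Construction of $\calD^{\mathrm{yes}}$ and $\calD^{\mathrm{no}}$:}
Fix $e$, and let $n$ be a common multiple of the indices of all $N_\pp$ with $\deg\pp=e$. Choose $\pp$ uniformly among the irreducible polynomials of degree $e$. Take a disjoint union of instances $\calI(\pp,\chi,\theta)$ with $n$ variables in total, using an independent uniformly random $\theta$ in each copy. Give the variables uniformly random distinct names from $\{1,\ldots,n\}$. We obtain $\calD^{\mathrm{yes}}$ when $\chi$ is trivial, and $\calD^{\mathrm{no}}$ when $\chi=\chi_\pp$.

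\medskip
The analysis consists of three lemmas, which are proved in Appendix~\ref{apx:lower}.

\begin{lemma}\label{lmm:consistent}
A $3r$-consistent \lin{} instance has $\sa_{k,r}(\calI)=m$ for every $k$.
\end{lemma}

\begin{lemma}\label{lmm:refute}
There is an absolute constant $\epsilon_0>0$ with the following property. If $\calI=\calI(\pp,\chi_\pp,\theta)$ has $n$ variables and $k\ge2^{15}\lceil\log\log(2n)\rceil$, then $\sa_k(\calI)\le(1-\epsilon_0)m$.
\end{lemma}

\begin{lemma}\label{lmm:distinguish}
Let $e$ be sufficiently large, and let $n$ be sufficiently large in terms of $e$. For every algorithm making at most $2^{e/4}$ queries, the acceptance probabilities under $\calD^{\mathrm{yes}}$ and $\calD^{\mathrm{no}}$ differ by less than $1/3$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thr:lower}]
Let $e=\lfloor2^{k/2^{16}}\rfloor$ and $c=2^{-17}$. An instance $\calI(\pp,\chi_\pp,\theta)$ with $\deg\pp=e$ has at most $2^{81e}$ variables, and
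\[ 2^{15}\lceil\log(81e+1)\rceil\le2^{15}(k/2^{16}+8)\le k \]
for large $k$. By Lemma~\ref{lmm:refute}, its $\SA_k$ value is at most $(1-\epsilon_0)m$. For large $k$ we also have $3\cdot2^{ck}<e/c_1$, so Lemma~\ref{lmm:consistent} gives (i).

A solution of $\SA_k$ on a disjoint union restricts to a solution on each part. Hence every instance of $\calD^{\mathrm{no}}$ has $\sa_k\le(1-\epsilon_0)m\le m-\epsilon_0n$. Every instance of $\calD^{\mathrm{yes}}$ has $\sa_k=m$. An estimate within $\epsilon_0n/3$ tells the two apart. By Lemma~\ref{lmm:distinguish}, it needs more than $2^{e/4}\ge2^{2^{ck}}$ queries. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:loglog}]
Consider $\calI(\pp,\chi_\pp,\theta)$ as $e=\deg\pp$ grows. Its size $n$ tends to infinity by (Q1). It is $\Omega(\log n)$-consistent because $n\le2^{81e}$. Lemma~\ref{lmm:refute} now gives the first claim.

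Conversely, suppose that an instance is $g$-consistent and that the radius $r=(k/\epsilon)^{O(k)}$ of Theorem~\ref{thr:local} satisfies $3r\le g$. Then Lemma~\ref{lmm:consistent} gives $\sa_k(\calI)\ge(1-\epsilon)m$. For $g=\Omega(\log n)$, this allows $k=\Omega(\log\log n/\log\log\log n)$.
\end{proof}

\appendix

\section{Robustness of $\SA_{k,r}$}\label{apx:robust}
\begin{proof}[Proof of Lemma~\ref{lmm:robust}]
Put $\delta=\eta/(tQ^3)$ and $B=\{v:\viol_v(y)>\delta\}$. Then $|B|\le\sum_v\viol_v(y)/\delta$. Let $u_S$ be the uniform distribution on $[q]^S$, and define
\[ \mu'_S=\mu^y_{S\setminus B}\otimes u_{S\cap B},\qquad \nu_S=(1-\delta Q)\mu'_S+\delta Q\,u_S. \]
Both families are consistent. The set $S\setminus B$ is empty or contains a variable outside $B$, so every entry of $\mu'_S$ is at least $-\delta$. Every entry of $u_S$ is at least $1/Q$. Hence $\nu$ is nonnegative.

All entries of $\mu^y_S$ and $\mu'_S$ have absolute value at most $Q$. So a constraint contributes at most $Q^2$ in absolute value to either objective. Only the at most $t|B|$ constraints meeting $B$ change when we pass from $\mu^y$ to $\mu'$. Therefore
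\[ \val(\nu)\ge(1-\delta Q)\val(\mu')\ge\val(\mu')-\delta Q^3tn\ge\val(\mu^y)-2tQ^2|B|-\eta n. \]
Since $2tQ^2/\delta=\Lambda$, this is the claimed bound. The statement about dependence is clear from the definition of $\nu_S$.
\end{proof}

\section{Proofs from Section~\ref{sec:lower}}\label{apx:lower}

\subsection{Proof of Lemma~\ref{lmm:consistent}}
\begin{proof}
For $\dist(u,v)\le r$, let $s(u,v)$ be the product of the right-hand sides along a walk of length at most $r$ from $u$ to $v$. By $3r$-consistency, this does not depend on the walk, and $s(u,v)s(v,w)=s(u,w)$ on every $r$-short triple. So a nonempty $r$-short set $S$ has exactly two assignments with $x_ux_v=s(u,v)$ for all $u,v\in S$, and they are negations of each other. Let $\mu_S$ be uniform on these two. This family is consistent, and it satisfies every constraint with probability $1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lmm:refute}}
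We begin with three lemmas about functions on $G$. Let $\|h\|$ be the largest absolute value of an entry of $h\in G$. By the Smith normal form, the double coset $KhK$ is determined by the \textit{type} $(\log\|h\|,\log\|h^{-1}\|)$ of $h$.

Call $\varphi:G\to[-1,1]$ \textit{radial} if it is constant on each double coset $KhK$ and $\varphi(h^{-1})=\varphi(h)$. We write $\varphi(i,j)$ for its value on type $(i,j)$, so that $\varphi(i,j)=\varphi(j,i)$. For finite signed measures on $G$, define the symmetric bilinear form
\[ \langle\xi,\zeta\rangle=\iint\varphi(g^{-1}h)\,d\xi(g)\,d\zeta(h). \]
We say that a radial function is \textit{$\kappa$-positive} if
\[ \langle\xi,\xi\rangle\ge-\kappa\quad\text{and}\quad\langle\xi,\zeta\rangle^2\le(\langle\xi,\xi\rangle+\kappa)(\langle\zeta,\zeta\rangle+\kappa) \]
whenever each of $\xi$ and $\zeta$ is a difference of two probability measures.

\begin{lemma}\label{lmm:cs}
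Let $\varphi$ be radial and $k\ge4$. If the matrix $(\varphi(h_i^{-1}h_j))_{i,j}$ is positive semidefinite for all $h_1,\ldots,h_k\in G$, then $\varphi$ is $(32/k)$-positive. If this holds for every $k$, then $\varphi$ is $0$-positive.
\end{lemma}
\begin{proof}
Draw $b=\lfloor k/4\rfloor\ge k/8$ independent samples from each of the four probability measures. Let $\tilde\xi$ and $\tilde\zeta$ be the corresponding differences of empirical measures. The form is positive semidefinite on measures supported on the samples, so Cauchy--Schwarz holds for $\tilde\xi$ and $\tilde\zeta$.

We have $\E\langle\tilde\xi,\tilde\zeta\rangle=\langle\xi,\zeta\rangle$. In $\langle\tilde\xi,\tilde\xi\rangle$, only the $2b$ terms pairing a sample with itself are biased, each by at most $2/b^2$. Hence $0\le\E\langle\tilde\xi,\tilde\xi\rangle\le\langle\xi,\xi\rangle+4/b$, and the same holds for $\zeta$. A second use of Cauchy--Schwarz, for the expectation, gives
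\[ \langle\xi,\zeta\rangle^2\le\E\langle\tilde\xi,\tilde\xi\rangle\cdot\E\langle\tilde\zeta,\tilde\zeta\rangle. \]
This proves the first claim. The second follows as $k\to\infty$.
\end{proof}

For $a,b\in F^2$, define
\[ U(a)=\begin{pmatrix}1&a_1&a_2\\0&1&0\\0&0&1\end{pmatrix},\qquad W(b)=\begin{pmatrix}1&0&b_2\\0&1&b_1\\0&0&1\end{pmatrix}. \]
Below, ``uniform'' refers to Haar probability measure. Let $\psi(p)$ be the average of $\varphi$ over the compact subgroup $U(\varpi^{-p}\calO^2)$. These subgroups increase with $p$. If $p\le p'$ and $\xi$ is the difference of the uniform measures on the two subgroups, then $\langle\xi,\xi\rangle=\psi(p)-\psi(p')$. So a $\kappa$-positive function satisfies
\begin{equation}\label{eq:monotone}
\psi(p')\le\psi(p)+\kappa\qquad(p\le p').
\end{equation}

The next lemma adapts the basic estimate of Lafforgue~\cite{Laf08}. The first factor on the right will telescope. This is what allows $\Omega(k)$ doublings, whereas bounding that factor by a constant would allow only $\Omega(\sqrt k)$.

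\begin{lemma}\label{lmm:move}
Let $\varphi$ be $\kappa$-positive. Let $\ell\ge\ell'>j\ge0$ be integers, with $\ell$ and $\ell'$ divisible by $3$, and put $M=(\ell+\ell')/3$. Then
\[ \bigl(\varphi(2M-j,M)-\varphi(2M-\ell',M)\bigr)^2\le\bigl(\psi(\ell-\ell')-\psi(\ell)+\kappa\bigr)\bigl(2^{1-j}+\kappa\bigr). \]
\end{lemma}
\begin{proof}
For $a,b\in\calO^2$, define elements $\alpha(a),\beta(b)$ of $G$ by
\[ \alpha(a)^{-1}=\varpi^{\ell/3}\,\diag(\varpi^{-\ell},1,1)\,U(a),\qquad \beta(b)=\varpi^{\ell'/3}\,W(b)\,\diag(1,1,\varpi^{-\ell'}). \]
With $w(a,b)=a_2+b_2+a_1b_1$, we have
\[ \alpha(a)^{-1}\beta(b)=\varpi^{M}\begin{pmatrix}\varpi^{-\ell}&\varpi^{-\ell}a_1&\varpi^{-3M}w(a,b)\\0&1&\varpi^{-\ell'}b_1\\0&0&\varpi^{-\ell'}\end{pmatrix}. \]
In the displayed matrix, without the scalar $\varpi^M$, the largest entry has absolute value $\max(2^{\ell},2^{3M}|w(a,b)|)$. All its $2\times2$ minors have absolute value at most $2^{3M}$, with equality for rows and columns $\{1,3\}$. The inverse of an element of $G$ is its adjugate. Hence
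\begin{equation}\label{eq:type}
\alpha(a)^{-1}\beta(b)\ \text{ has type }\ \bigl(2M-\min(\ord\,w(a,b),\ \ell'),\ M\bigr).
\end{equation}

We now define three kinds of probability measures.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item $A$ is the law of $\alpha(a')$ for $a'$ uniform in $\calO^2$.
\item $A_a$ is the law of $\alpha(a')$ for $a'$ uniform in $a+\varpi^{\ell'}\calO^2$.
\item $B_{a,i}$, for $i\in\{j,\ell'\}$, is the law of $\beta(b)$, where $b_1$ is uniform in $\calO$ and $b_2=\varpi^i-a_2-a_1b_1$.
\end{itemize}
Put $\xi_a=A_a-A$ and $\zeta_a=B_{a,j}-B_{a,\ell'}$, and let $a$ be uniform in $\calO^2$. We compute the three inner products.

First, $\alpha(a')^{-1}\alpha(a'')=U(\varpi^{-\ell}(a'-a''))$. Thus $\langle A_a,A_a\rangle=\psi(\ell-\ell')$ and $\langle A_a,A\rangle=\langle A,A\rangle=\psi(\ell)$. For every $a$, this gives
\begin{equation}\label{eq:xx}
\langle\xi_a,\xi_a\rangle=\psi(\ell-\ell')-\psi(\ell).
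\end{equation}

Second, if $a'$ and $b$ are drawn as in $A_a$ and $B_{a,i}$, then $w(a',b)\equiv\varpi^i$ modulo $\varpi^{\ell'}$. By~\eqref{eq:type}, $\langle A_a,B_{a,i}\rangle=\varphi(2M-i,M)$. After averaging over $a$, the point $b$ is uniform in $\calO^2$ for both values of $i$, so $\E_a\langle A,\zeta_a\rangle=0$. Therefore
\begin{equation}\label{eq:xz}
\E_a\langle\xi_a,\zeta_a\rangle=\varphi(2M-j,M)-\varphi(2M-\ell',M).
\end{equation}

Third, $\E_a\langle\zeta_a,\zeta_a\rangle$ is a sum of four terms $\pm\E\,\varphi(\beta(b)^{-1}\beta(b'))$, two of each sign. Here $b$ and $b'$ are drawn independently given $a$, as in $B_{a,i}$ and $B_{a,i'}$ with $i,i'\in\{j,\ell'\}$. Condition on $b_1$ and $b'_1$, and suppose that $\ord(b_1-b'_1)\le j$. We have
\[ b_2=\varpi^i-a_2-a_1b_1,\qquad b'_2-b_2=\varpi^{i'}-\varpi^i+a_1(b_1-b'_1), \]
and $\varpi^{i'}-\varpi^i$ lies in the ideal $(b_1-b'_1)\calO$. So $(b_2,\,b'_2-b_2)$ is uniform on $\calO\times(b_1-b'_1)\calO$, whatever $i$ and $i'$ are, and the four terms cancel. The remaining event $\ord(b_1-b'_1)>j$ has probability $2^{-j-1}$. Hence
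\begin{equation}\label{eq:zz}
\E_a\langle\zeta_a,\zeta_a\rangle\le4\cdot2^{-j-1}=2^{1-j}.
\end{equation}

Finally, $(\E_a\langle\xi_a,\zeta_a\rangle)^2\le\E_a[\langle\xi_a,\zeta_a\rangle^2]$. The lemma follows from $\kappa$-positivity and \eqref{eq:xx}--\eqref{eq:zz}.
\end{proof}

Let $\Phi(p)=\varphi(2p,3p)$, which is the value of $\varphi$ at $h_p=\diag(\varpi^{-2p},\varpi^{-p},\varpi^{3p})$.

\begin{lemma}\label{lmm:double}
Let $\varphi$ be $\kappa$-positive. For every positive multiple $p$ of $3$,
\begin{equation}\label{eq:double}
|\Phi(2p)-\Phi(p)|\le2\sqrt{\bigl(\psi(p)-\psi(8p)+3\kappa\bigr)\bigl(2^{1-2p}+\kappa\bigr)}.
\end{equation}
Moreover, if $L$ is a positive integer with $L\kappa\le2^{-10}$, then $|\Phi(6\cdot2^L)-\Phi(6)|\le1/4$.
\end{lemma}
\begin{proof}
Lemma~\ref{lmm:move} with $(\ell,\ell',j)=(5p,4p,2p)$ compares $\Phi(p)=\varphi(2p,3p)$ with $\varphi(4p,3p)=\varphi(3p,4p)$. With $(\ell,\ell',j)=(7p,5p,2p)$, it compares $\varphi(3p,4p)$ with $\varphi(6p,4p)=\Phi(2p)$. The first factors in the two bounds are $\psi(p)-\psi(5p)+\kappa$ and $\psi(2p)-\psi(7p)+\kappa$. By~\eqref{eq:monotone}, both lie between $0$ and $\psi(p)-\psi(8p)+3\kappa$. This proves~\eqref{eq:double}.

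Now sum~\eqref{eq:double} over $p_i=6\cdot2^i$ for $0\le i<L$. Since $|\psi|\le1$, telescoping gives $\sum_i(\psi(p_i)-\psi(p_{i+3}))\le6$. Also $\sum_i2^{1-2p_i}\le2^{-10}$. By Cauchy--Schwarz,
\[ |\Phi(p_L)-\Phi(p_0)|\le2\sqrt{(6+3L\kappa)(2^{-10}+L\kappa)}\le2\sqrt{7\cdot2^{-9}}<1/4.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:refute}]
Let $\mu$ be a feasible solution of $\SA_k$ with value $(1-\epsilon)m$. We bound $\epsilon$ from below.

\medskip\noindent\textit{The correlation function.}
Let $N=N_\pp$ and $N'=\ker\chi_\pp$, and let $Y$ be the set of the $2n$ cosets $N'\gamma$. Associate with $N'\gamma$ the literal $\theta(\gamma)x_{N\gamma}$, which is well defined. For $y,y'\in Y$, let $C(y,y')$ be the expectation under $\mu$ of the product of the two literals.

Any $k$ literals have a joint distribution under $\mu$. Hence the matrix $(C(y_i,y_j))_{i,j}$ is positive semidefinite for all $y_1,\ldots,y_k\in Y$, and $1-C$ satisfies the triangle inequality. The two cosets of $N'$ inside a coset of $N$ carry opposite literals. So the entries of $C$ sum to $0$.

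For $g\in G$, write $g=\gamma u$ with $\gamma\in\Gamma$ and $u\in K$, and put $[g]=N'\gamma\in Y$. This depends only on $N'g$. Since $G$ is unimodular, the compact space $N'\backslash G$ has a right-invariant probability measure. A sample from it is $N'\gamma u$, where $\gamma$ is a uniformly random member of a set of representatives for $Y$ and $u$ is uniform in $K$. Using this measure, define
\[ \varphi(h)=\E_{g}\,C([g],[gh]). \]
By invariance, $\varphi(h^{-1}h')=\E_gC([gh],[gh'])$. Since $[gu]=[g]$ for $u\in K$, the function $\varphi$ is radial. By Lemma~\ref{lmm:cs}, it is $\kappa$-positive with $\kappa=32/k$. For $L=\lceil\log\log(2n)\rceil$ we have $L\kappa\le2^{-10}$, so Lemma~\ref{lmm:double} gives
\begin{equation}\label{eq:transfer}
\Phi(6)\le\Phi(6\cdot2^L)+1/4.
\end{equation}

\noindent\textit{Large distance.}
Diagonalize the symmetric matrix $C$ as $\sum_{i=1}^{2n}\lambda_if_if_i^{\top}$, with Euclidean unit vectors $f_i\in\mathbb R^Y$. Then $|f_i(y)|\le1$ for all $y$, and $\sum_i|\lambda_i|\le4n^2$. We have $\varphi=\sum_i\lambda_i\varphi_i$, where $\varphi_i(h)=\E_gf_i([g])f_i([gh])$.

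Each $\varphi_i$ is radial, and it is $0$-positive by Lemma~\ref{lmm:cs}. For such a function the right-hand side of~\eqref{eq:double} is at most $4\cdot2^{-p}$. Hence $|\Phi(2p)-\Phi(p)|\le16n^22^{-p}$ for every positive multiple $p$ of $3$.

Apply Lemma~\ref{lmm:hm} to the functions of mean zero in $L^2(N'\backslash G)$. It shows that $\varphi_i(h_p)$ tends to the square of the mean of $f_i$ as $p\to\infty$. So $\Phi(p)$ tends to the average entry of $C$, which is $0$. Summing the differences along $p,2p,4p,\ldots$ gives $|\Phi(p)|\le32n^22^{-p}$.

For $p=6\cdot2^L$ we have $2^{-p}\le(2n)^{-6}$. Since $n\ge2$, it follows that $|\Phi(6\cdot2^L)|\le1/4$. By~\eqref{eq:transfer}, $\Phi(6)\le1/2$.

\medskip\noindent\textit{Bounded distance.}
The constraint given by $N\gamma$ and $\sigma$ is violated with probability $(1-C(y,y\sigma))/2$, where $y=N'\gamma$. So $\E_y[1-C(y,y\sigma)]\le2|\Sigma|\epsilon$ for each $\sigma\in\Sigma$. Right multiplication by an element of $\Gamma$ permutes $Y$. By the triangle inequality, every $\gamma'\in\Gamma$ of length at most $\ell$ therefore satisfies
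\[ \E_y[1-C(y,y\gamma')]\le2\ell|\Sigma|\epsilon. \]
The set $\Gamma\cap Kh_6K$ is finite, since $\Gamma$ is discrete. Let $\ell_0\ge1$ bound the lengths of its elements. This is an absolute constant. For each $u\in K$ we have $uh_6\in\gamma'K$ for some $\gamma'$ in this set, and then $[\gamma uh_6]=N'\gamma\gamma'$ for all $\gamma\in\Gamma$. Averaging over $\gamma$ and $u$ gives $1-\Phi(6)\le2\ell_0|\Sigma|\epsilon$.

Together with $\Phi(6)\le1/2$, this yields $\epsilon\ge\epsilon_0:=1/(4\ell_0|\Sigma|)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lmm:distinguish}}
\begin{proof}
By averaging, it suffices to consider a deterministic algorithm with $T\le2^{e/4}$ queries. We compare each of the two distributions with the following ideal experiment, which involves neither $\pp$ nor $\chi$.

The ideal experiment answers queries from disjoint copies of the Cayley graph of $\Gamma$. When the algorithm queries a name that has not appeared before, the name is assigned to the identity element of a new copy. A query at a group element $\delta$ exposes the appropriate neighbor $\delta\sigma$ or $\delta\sigma^{-1}$ in the same copy. A newly exposed neighbor receives a uniformly random unused name. Every exposed element carries an independent uniform sign, and the right-hand side of a constraint is the product of the signs at its two ends.

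Now consider $\calD^{\mathrm{yes}}$ or $\calD^{\mathrm{no}}$, and reveal the names and the values of $\theta$ only when they are needed. A new name queried by the algorithm belongs to a uniformly random unseen variable. If this variable is $N_\pp\gamma_0$ in an untouched copy, identify the ideal element $\delta$ with the element $\gamma_0\delta$ for that copy. Elements in distinct cosets of $N_\pp$ have independent uniform values of $\theta$, and a newly seen variable has a uniformly random unused name. So we can couple the real and ideal experiments to give identical answers until one of the following occurs.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(a)] A new name queried by the algorithm lies in a copy that was already touched.
\item[(b)] Two distinct exposed elements $\delta,\delta'$ of one ideal copy satisfy $\delta^{-1}\delta'\in N_\pp$.
\end{itemize}
In (b) we used that $N_\pp$ is normal.

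Each copy has at most $2^{81e}$ variables. So (a) has probability at most $T^2\,2^{81e}/(n-2T)$.

We bound (b) in the ideal experiment, whose outcome is independent of $\pp$. At most $2T$ elements are exposed. They form at most $2T^2$ pairs, and for a pair in the same copy $\delta^{-1}\delta'$ has length at most $T$. There are at least $2^e/(2e)$ irreducible polynomials of degree $e$ over $\bbF_2$. By (Q2), the probability of (b) is at most
\[ 2T^2\cdot c_1T\cdot\frac{2e}{2^e}\le4c_1e\,2^{-e/4}. \]

For large $e$, and then large $n$, the two bounds sum to less than $1/6$. Thus the transcript under either distribution is at total variation distance less than $1/6$ from the ideal one, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
\bibitem{ALN12} S.~Arora, L.~Lov\'asz, I.~Newman, Y.~Rabani, Y.~Rabinovich, and S.~Vempala. Local versus global properties of metric spaces. \textit{SIAM J. Comput.}, 41(1):250--271, 2012.
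\bibitem{BS01} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \textit{Electron. J. Probab.}, 6, 2001.
\bibitem{CS98} D.~I. Cartwright and T.~Steger. A family of $\tilde A_n$-groups. \textit{Israel J. Math.}, 103:125--140, 1998.
\bibitem{CLRS16} S.~O. Chan, J.~R. Lee, P.~Raghavendra, and D.~Steurer. Approximate constraint satisfaction requires large LP relaxations. \textit{J. ACM}, 63(4), 2016.
\bibitem{CMM09} M.~Charikar, K.~Makarychev, and Y.~Makarychev. Integrality gaps for Sherali--Adams relaxations. In \textit{STOC}, 2009.
\bibitem{DM90} M.~Deza and H.~Maehara. Metric transforms and Euclidean embeddings. \textit{Trans. Amer. Math. Soc.}, 317:661--671, 1990.
\bibitem{DFHT21} I.~Dinur, Y.~Filmus, P.~Harsha, and M.~Tulsiani. Explicit SoS lower bounds from high-dimensional expanders. In \textit{ITCS}, 2021.
\bibitem{FK07} W.~Fernandez de la Vega and C.~Kenyon-Mathieu. Linear programming relaxations of maxcut. In \textit{SODA}, 2007.
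\bibitem{FW56} M.~Frank and P.~Wolfe. An algorithm for quadratic programming. \textit{Naval Res. Logist. Quart.}, 3:95--110, 1956.
\bibitem{GT18} M.~Ghosh and M.~Tulsiani. From weak to strong linear programming gaps for all constraint satisfaction problems. \textit{Theory of Computing}, 14(10):1--33, 2018.
\bibitem{GR02} O.~Goldreich and D.~Ron. Property testing in bounded degree graphs. \textit{Algorithmica}, 32(2):302--343, 2002.
\bibitem{HST20} S.~B. Hopkins, T.~Schramm, and L.~Trevisan. Subexponential LPs approximate Max-Cut. In \textit{FOCS}, 2020.
\bibitem{HM79} R.~E. Howe and C.~C. Moore. Asymptotic properties of unitary representations. \textit{J. Funct. Anal.}, 32:72--96, 1979.
\bibitem{KL26} P.~K. Kothari and A.~D. Lin. An approximate Cauchy--Schwarz inequality and improved bounds for Sherali--Adams refutation of semirandom CSPs. arXiv:2608.18048, 2026.
\bibitem{KMR17} P.~K. Kothari, R.~Meka, and P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. In \textit{STOC}, 2017.
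\bibitem{KMW06} F.~Kuhn, T.~Moscibroda, and R.~Wattenhofer. The price of being near-sighted. In \textit{SODA}, 2006.
\bibitem{Laf08} V.~Lafforgue. Un renforcement de la propri\'et\'e (T). \textit{Duke Math. J.}, 143(3):559--602, 2008.
\bibitem{LSV05} A.~Lubotzky, B.~Samuels, and U.~Vishne. Explicit constructions of Ramanujan complexes of type $\tilde A_d$. \textit{European J. Combin.}, 26(6):965--993, 2005.
\bibitem{OS21} R.~O'Donnell and T.~Schramm. Sherali--Adams strikes back. \textit{Theory of Computing}, 17(9):1--30, 2021.
\bibitem{RS09} P.~Raghavendra and D.~Steurer. How to round any CSP. In \textit{FOCS}, 2009.
\bibitem{SA90} H.~D. Sherali and W.~P. Adams. A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems. \textit{SIAM J. Discrete Math.}, 3(3):411--430, 1990.
\bibitem{Yos11} Y.~Yoshida. Optimal constant-time approximation algorithms and (unconditional) inapproximability results for every bounded-degree CSP. In \textit{STOC}, 2011.
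\end{thebibliography}

\end{document}
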